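\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tmix}{t^{\oplus}_{\mathrm{mix}}}

\title[Random-field Ising dynamics in the ordered phase]{The Huse--Fisher law for the ordered phase of the random-field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the heat-bath dynamics of the Ising model on $\Z^d$, $d\ge3$, in an IID Gaussian field of variance $\eps^2$. The inverse temperature $\beta$ is large and $\eps$ is small, so that long-range order holds. Huse and Fisher predicted in 1987 that the averaged spin autocorrelation $\bar\rho(t)$ of the plus phase decays like $\exp(-k(\log t)^{\gamma})$, where $\gamma=\frac{d-2}{d-1}$. We prove that for large $t$
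$$ c\,\eps^{-2}\big(\beta^{-1}\log t\big)^{\gamma}\le -\log\bar\rho(t)\le C\,\eps^{-2}\big(\beta^{-1}\log t\big)^{\gamma},$$
with constants depending only on $d$. We also consider a box of side $N$ with plus boundary condition, started from the all-plus configuration. The logarithm of its mixing time is of order $\beta(\eps^2\log N)^{1/\gamma}$ with high probability. The proof adapts the strategy of traps and censoring that Lacoin and Yang used for the exclusion process in a random environment.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The Ising model in a random field is the standard example of a ferromagnet whose order competes with impurities. Its equilibrium behaviour agrees with the argument of Imry and Ma \cite{IM}. In two dimensions any amount of disorder destroys long-range order \cite{AW}. In dimension $d\ge3$ order survives at low temperature if the field is weak \cite{Imb,BK,DZ,DLX}.

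Much less has been proved about the dynamics. The rigorous results known to us require a strong field or a decay of boundary influence (see Section \ref{sec:related}), and so exclude the ordered phase. That phase is the subject of this paper.

Our starting point is the work of Lacoin and Yang \cite{LY} on a different system, the exclusion process in a one-dimensional random environment. They bound its mixing time from below using the deepest \emph{trap}, a large deviation of the potential on a stretch of logarithmic length. For the upper bound they censor the dynamics so that particles are carried one at a time through windows about as large as the traps. Inside a window they can afford a crude flow estimate, exponential in its size. We show that this strategy can be carried over to the random-field Ising model, where it gives matching exponents:
\begin{itemize}
\item A trap is a cube of side $\ell$ on which the mean field is of order $-1/\ell$. It has probability $e^{-O(\ell^{d-2})}$, and we show that it delays relaxation by a time $e^{c\ell^{d-1}}$.
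\item We censor the dynamics so that the spins are released one at a time. The window used for a spin is the region enclosed by its own minus cluster, and the flow estimate is exponential only in the surface of that region.
\end{itemize}

\subsection{The Ising model in a random field}
Informally, the process evolves as follows.
\begin{itemize}
\item[(A)] Each site $x$ carries a spin $\sigma_x=\pm1$ and a random field $h_x$, which does not change with time.
\item[(B)] At rate one, each spin is resampled from its equilibrium law given its neighbours and its field.
\end{itemize}
Huse and Fisher \cite{HF} argued that relaxation in an ordered phase is dominated by rare, long-lived droplets of the opposite phase. For random fields in dimension $d>2$ they predicted that the spatially averaged autocorrelation behaves like
\begin{equation}\label{HFlaw}
\exp\big(-k(\log t)^{\gamma}\big),\qquad \gamma:=\frac{d-2}{d-1},
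\end{equation}
for some non-universal $k$. This is slower than any power of $t$. To our knowledge neither an upper nor a lower bound of this form has been proved. We address two questions.
\begin{itemize}
\item[(1)] Does the autocorrelation in the plus phase decay as in \eqref{HFlaw}?
\item[(2)] How long does a finite system need to reach the plus phase when all its spins are initially plus?
\end{itemize}
At low temperature and weak disorder we answer (1) positively, with $k$ determined up to a factor that depends only on $d$. The answer to (2) is a time that is quasi-polynomial, but not polynomial, in the size of the system.

\section{Model and results}

\subsection{The Gibbs measure and its droplets}
Fix $d\ge3$ and $\beta\ge1$. For finite $\Lambda\subset\Z^d$, let $\Omega_\Lambda$ be the set of $\sigma\in\{-1,1\}^{\Z^d}$ that equal $1$ outside $\Lambda$. Given a field $\phi\in\R^{\Z^d}$, let $\mu^\phi_\Lambda$ be the probability on $\Omega_\Lambda$ proportional to
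$$ w^\phi_\Lambda(\sigma):=\exp\Big(\beta\sum_{\{x,y\}}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda}\phi_x\sigma_x\Big),$$
where the first sum runs over the edges that meet $\Lambda$. The \emph{plus phase} $\mu^\phi$ is the limit of $\mu^\phi_\Lambda$ as $\Lambda\uparrow\Z^d$. We write $\oplus$ for the all-plus configuration. Given $B\subset\Z^d$, we let $\sigma^B$ and $\phi^B$ be obtained from $\sigma$ and $\phi$ by changing the signs on $B$, and $\sigma^x:=\sigma^{\{x\}}$.

The random field $h=(h_x)_{x\in\Z^d}$ consists of independent centred Gaussian variables of variance $\eps^2$. Its law is $\PP$.

A \emph{droplet} is a finite non-empty connected set $A\subset\Z^d$ whose complement is connected. We let $\partial A$ be the set of edges with exactly one end in $A$. A \emph{minus cluster} of $\sigma\in\Omega_\Lambda$ is a connected component of $\{x:\sigma_x=-1\}$. Adding to it the finite components of its complement gives a droplet, which we call a \emph{hull} of $\sigma$. If $A$ is a hull, each edge of $\partial A$ has a minus spin inside $A$ and a plus spin outside. If $\Lambda^c$ is connected, all hulls lie in $\Lambda$. We set
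$$ E_A:=\{A\text{ is a hull}\},\qquad \cL_{x,m}:=\{x\text{ belongs to a hull $A$ with }|\partial A|\ge m\}.$$

\subsection{The dynamics}
\subsubsection{Definition}
Write $\mu=\mu^\phi_\Lambda$. The heat-bath dynamics on $\Omega_\Lambda$ jumps from $\sigma$ to $\sigma^x$, $x\in\Lambda$, at rate $\mu(\sigma^x)/(\mu(\sigma)+\mu(\sigma^x))$. It is reversible for $\mu$. Its semigroup is $P^{\Lambda}_t$ and its Dirichlet form is
$$ \cE_\Lambda(g):=\sum_{\{\sigma,\sigma^x\}}\frac{\mu(\sigma)\mu(\sigma^x)}{\mu(\sigma)+\mu(\sigma^x)}\big(g(\sigma^x)-g(\sigma)\big)^2,$$
the sum being over unordered pairs. The rates are local and at most one, so they also define a dynamics on $\Z^d$, reversible for $\mu^\phi$ \cite{Lig}. Its semigroup is $P_t$. The dependence of these objects on $\phi$ is left implicit.

\subsubsection{Autocorrelation and mixing time}
The autocorrelation at $x$, and the excess magnetization at the origin after a start from $\oplus$, are
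$$ \rho^\phi_x(t):=\Cov_{\mu^\phi}(\sigma_x,P_t\sigma_x),\qquad \delta^\phi(t):=P_t\sigma_0(\oplus)-\mu^\phi(\sigma_0).$$
We set $\bar\rho(t):=\EE[\rho_0^h(t)]$ and $\bar\delta(t):=\EE[\delta^h(t)]$. By the ergodic theorem, $\bar\rho(t)$ is almost surely the spatial average of $\rho^h_x(t)$, which is the quantity considered in \cite{HF}. For $\Lambda=\{1,\dots,N\}^d$ and the field $h$ we set
$$ \tmix(N):=\inf\big\{t\ge0:\ \|P^\Lambda_t(\oplus,\cdot)-\mu^h_\Lambda\|_{\mathrm{TV}}\le1/4\big\}.$$

\subsection{Results}
\subsubsection{A bound valid for every field}
The first result is deterministic. It bounds the effect of freezing one spin, and it is the source of all our upper bounds.

\begin{proposition}\label{prop:release}
There is $C_1=C_1(d)$ with the following property. Let $\Lambda$ be finite with connected complement, let $\phi$ be any field, and let $\mu=\mu^\phi_\Lambda$. Then for all $x\in\Lambda$, $m\ge1$ and increasing $g:\Omega_\Lambda\to[0,1]$,
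$$ \mu(g\mid\sigma_x=1)-\mu(g)\le\mu(\cL_{x,m})+e^{C_1\beta m+\beta|\phi_x|}\sqrt{\cE_\Lambda(g)}.$$
\end{proposition}

\subsubsection{Relaxation in a random field}
For each $d\ge3$ there are positive constants $\beta_0,\eps_0,c,C$, depending only on $d$, such that the next two theorems hold whenever $\beta\ge\beta_0$ and $0<\eps\le\eps_0$. Recall that $\gamma=(d-2)/(d-1)$.

\begin{theorem}\label{th:auto}
For all sufficiently large $t$,
\begin{equation}\label{main}
\exp\big(-C\eps^{-2}(\beta^{-1}\log t)^\gamma\big)\le\bar\rho(t)\le2\bar\delta(t)\le\exp\big(-c\,\eps^{-2}(\beta^{-1}\log t)^\gamma\big).
\end{equation}
On the other hand, $\PP$-almost surely, $\rho^h_0(t)\le2\delta^h(t)\le t^{-c}$ for all sufficiently large $t$.
\end{theorem}

\begin{theorem}\label{th:mix}
With $\PP$-probability tending to one as $N\to\infty$,
$$ \exp\big(c\beta(\eps^2\log N)^{1/\gamma}\big)\le\tmix(N)\le\exp\big(C\beta(\eps^2\log N)^{1/\gamma}\big).$$
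\end{theorem}

In dimension three, $-\log\bar\rho(t)$ is thus of order $\sqrt{\log t}$, and $\log\tmix(N)$ is of order $(\log N)^2$.

\subsection{Related work}\label{sec:related}
\subsubsection{Dynamics with disorder}
Relaxation of disordered magnets in the Griffiths regime was studied in \cite{GZ,CMM}. For random fields, El Alaoui, Eldan, Gheissari and Piana \cite{EEGP} prove a weak Poincar\'e inequality when weak spatial mixing holds in expectation, and fast mixing when strong spatial mixing does. See also \cite{Han} for graphs of bounded degree. The hypotheses of \cite{EEGP} fail when two phases coexist. That paper also builds a sampler by running the dynamics on an increasing sequence of domains, and the scheme of Section \ref{sec:upper} is a monotone relative of this construction.

Inside an ordered phase, the closest earlier result is that of Wouts \cite{Wou}. For the bond-diluted Ising model he bounded the averaged autocorrelation from below by a power of $t$, by exhibiting rare regions that trap a droplet.

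\subsubsection{Dynamics without disorder}
For the pure model at low temperature, Gheissari and Sinclair \cite{GS} obtained quasi-polynomial mixing in all dimensions from a random ground state. In the plane with plus boundary condition, the quasi-polynomial worst-case bound of \cite{LMST} was recently improved to a polynomial one by Ganguly and Gheissari \cite{GG}. Theorem \ref{th:mix} shows that in dimension $d\ge3$ an arbitrarily weak random field rules out a polynomial bound, even for the start $\oplus$.

\subsubsection{Borrowed tools}
The equilibrium estimates of Section \ref{sec:equil} use the idea of Ding and Zhuang \cite{DZ} of flipping spins and fields together, and the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}. We give the proofs because we need tail bounds in the size of the droplet, in the presence of a deterministic field and of a constraint. Constraining droplets to be subcritical is a standard device in metastability \cite{Sch}. Lemma \ref{lem:flow} is a classical canonical path bound \cite{Mar}.

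\subsection{Interpretation of the results and open questions}
The exponent $\gamma$ comes from the balance identified in \cite{HF}. A field of order $-1/\ell$ on a cube of side $\ell$ compensates the surface energy of a minus droplet of the same size. Such a field has probability $\exp(-\Theta(\ell^{d-2}/\eps^2))$. The cube then has two competing states, separated by a barrier of order $\beta\ell^{d-1}$. Setting this barrier equal to $\log t$ gives Theorem \ref{th:auto}, and setting the probability equal to $N^{-d}$ gives Theorem \ref{th:mix}. The almost sure bound in Theorem \ref{th:auto} confirms that the slow decay of the average is due to rare sites.

In \cite{LY} the cost of a trap and its barrier are both linear in its length, which is why polynomial times appear there. The windows in \cite{LY} are deterministic intervals. Here deterministic cubes would lose the exponent, because a hull with surface $m$ may have diameter of order $m$. This is the reason for using the hull itself as the window.

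Three questions remain open. We do not prove that $-\log\bar\rho(t)/(\log t)^\gamma$ converges. We do not treat the whole ordered phase, or non-Gaussian fields. Finally, Theorem \ref{th:mix} gives only a lower bound for the worst-case mixing time, which should be much larger because of the pinning of domain walls \cite{Vil}.

\subsection*{Organization}
Section \ref{sec:prelim} contains the facts we need on monotonicity, droplets and equilibrium. Proposition \ref{prop:release} is proved in Section \ref{sec:flow}. The lower bounds of the two theorems are proved in Section \ref{sec:lower}, and the upper bounds in Section \ref{sec:upper}.

\subsection*{Notation}
The positive constants $c,C$ depend only on $d$ and may change from line to line. Numbered constants are fixed. A threshold implied by the word ``large'' may also depend on $\beta$ and $\eps$. Distances are in the supremum norm, and a box is a product of finite intervals. In statements about $\PP$ we always assume $\beta\ge\beta_0$ and $\eps\le\eps_0$.

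\section{Technical preliminaries}\label{sec:prelim}

\subsection{Partial order and graphical construction}\label{sec:mono}
Configurations are ordered sitewise. The following facts hold for every field and are standard \cite{Lig,Mar}.

The measure $\mu_\Lambda^\phi$ satisfies the FKG inequality. Conditioning it on plus spins in $\Lambda\setminus U$ gives $\mu^\phi_U$, which therefore dominates $\mu^\phi_\Lambda$.

All the dynamics can be built from the same Poisson clocks and uniform variables. This coupling preserves the order, so $P^\Lambda_t$ and $P_t$ map increasing functions to increasing functions. Freezing some spins at $+1$ can only raise the process. Since information propagates at finite speed,
\begin{equation}\label{conv}
\rho^\phi_{x,\Lambda}(t):=\Cov_{\mu^\phi_\Lambda}(\sigma_x,P^\Lambda_t\sigma_x)\longrightarrow\rho^\phi_x(t)\quad\text{as }\Lambda\uparrow\Z^d.
\end{equation}

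By reversibility, $\rho^\phi_{x,\Lambda}(t)=\Var_{\mu^\phi_\Lambda}(P^\Lambda_{t/2}\sigma_x)$. The spectral theorem gives
\begin{equation}\label{energy}
\cE_\Lambda(P_t^\Lambda g)\le1/t\quad\text{for }g:\Omega_\Lambda\to[0,1].
\end{equation}
For an event $\cS$, the stationary chain jumps from $\cS$ to $\cS^c$ at mean rate $\cE_\Lambda(\ind_\cS)$.

Finally, $g=P_t\sigma_0$ is increasing and has mean $\mu(\sigma_0)$ under $\mu=\mu^\phi$. Hence
\begin{equation}\label{middle}
\rho^\phi_0(t)\le\mu\big(|g-\mu(g)|\big)=2\mu\big((g-\mu(g))_+\big)\le2\delta^\phi(t).
\end{equation}
This proves the inequalities between $\rho$ and $\delta$ in Theorem \ref{th:auto}.

\subsection{Geometry of droplets}
A droplet $A$ satisfies
\begin{equation}\label{iso}
|A|^{(d-1)/d}\le|\partial A|,\qquad\operatorname{diam}A\le|\partial A|.
\end{equation}
Moreover $\partial A$ is connected when two edges of a common unit square are declared adjacent \cite{Tim}. It follows that
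\begin{equation}\label{count}
\#\{\text{droplets }A\ni x:\ |\partial A|=n\}\le e^{Cn}.
\end{equation}
Let $R$ be a cube of side $s$, or the union of two adjacent such cubes. For every $A\subset\Z^d$,
\begin{equation}\label{reliso}
\#\{\text{edges of $\partial A$ inside }R\}\ge cs^{-1}\min\big(|R\cap A|,|R\setminus A|\big).
\end{equation}
To see this, join each site of $R\cap A$ to each site of $R\setminus A$ by changing one coordinate at a time. Every such path crosses $\partial A$, and each edge is used at most $Cs^{d+1}$ times.

\subsection{Equilibrium estimates}\label{sec:equil}
We set
$$ p_m:=\exp(-c_0\,\eps^{-2}m^\gamma),$$
where $c_0=c_0(d)\in(0,1/2)$ is small enough for the next lemma to hold.

\begin{lemma}\label{lem:chain}
Let $(X_B)$ be random variables indexed by the finite subsets of $\Z^d$. Assume that $X_\emptyset=0$ and that for $B\ne B'$ and $u>0$,
\begin{equation}\label{subgauss}
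\PP(X_B-X_{B'}>u)\le\exp\Big(-\frac{u^2}{8\eps^2|B\triangle B'|}\Big).
\end{equation}
Fix $x\in\Z^d$ and $m\ge1$. With probability at least $1-p_m$, we have $X_A\le|\partial A|/2$ for all droplets $A\ni x$ with $|\partial A|\ge m$.
\end{lemma}

\begin{proof}
Fix $n\ge m$ and consider the droplets $A\ni x$ with $|\partial A|=n$. For $k\ge0$, let $A^{(k)}$ be the union of the cubes $2^kz+[0,2^k)^d$, $z\in\Z^d$, at least half of whose sites are in $A$. Thus $A^{(0)}=A$. Summing \eqref{reliso} over these cubes gives $|A\triangle A^{(k)}|\le C2^kn$, and so
\begin{equation}\label{symdiff}
|A^{(k)}\triangle A^{(k+1)}|\le C2^kn.
\end{equation}
A \emph{face} of $A^{(k)}$ is a pair of adjacent cubes exactly one of which lies in $A^{(k)}$. By \eqref{reliso}, a face contains at least $c2^{k(d-1)}$ edges of $\partial A$. Hence there are at most
$$n_k:=\lfloor C_0n2^{-k(d-1)}\rfloor$$
faces, for some constant $C_0\ge1$. Let $K$ be the least $k$ with $n_k=0$. Then $A^{(K)}=\emptyset$ and $n2^{-K}\ge cn^\gamma$.

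We now count the possible sets $A^{(k)}$ for $k<K$. Each is determined by its faces. Since $\partial A$ is connected, it can be toured in at most $2n$ steps of bounded length, starting within distance $n$ of $x$. List the faces in the order in which the tour meets them, and repeat the last one until the list has $n_k$ entries. Each entry is specified by a direction and by its displacement from the previous entry (from the cube of $x$ for the first entry). In units of $2^k$, these displacements have total length at most
$$C(n2^{-k}+n_k)\le Cn_k2^{k(d-2)}.$$
The number of such lists is at most $(C2^{k(d-2)})^{dn_k}$. Therefore the pair $(A^{(k)},A^{(k+1)})$ takes at most $e^{Cs_k}$ values, where $s_k:=(k+1)n2^{-k(d-1)}$.

Set
$$u_k:=c_1n\big(\sqrt{k+1}\;2^{-k(d-2)/2}+2^{(k-K)/2}\big).$$
Because $d\ge3$, we can choose $c_1=c_1(d)$ so that $\sum_{k<K}u_k\le n/2$. We also have $u_k^2/(2^kn)\ge c(s_k+n^\gamma)$. By \eqref{subgauss} and \eqref{symdiff}, for $\eps_0$ small,
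$$ \PP\big(\exists A:\ X_{A^{(k)}}-X_{A^{(k+1)}}>u_k\big)\le e^{Cs_k-c\eps^{-2}(s_k+n^\gamma)}\le e^{-c\eps^{-2}n^\gamma}.$$
If none of these events occurs, then $X_A\le n/2$ for all the droplets considered. The sum of the probabilities over $k<K\le Cn$ and $n\ge m$ is at most $p_m$ if $c_0$ and $\eps_0$ are small.
\end{proof}

Let $\Lambda$ be finite, and let $b\in\R^{\Z^d}$ and $\emptyset\ne\cS\subset\Omega_\Lambda$ be deterministic. Define
\begin{equation}\label{defX}
Z(h):=\sum_{\sigma\in\cS}w_\Lambda^{h+b}(\sigma),\qquad X_B:=\frac1\beta\log\frac{Z(h^B)}{Z(h)}.
\end{equation}
These variables satisfy \eqref{subgauss}, as observed in \cite{DZ}. Indeed $h^{B'}$ has the same law as $h$, so $X_B-X_{B'}$ has the same law as $X_{B\triangle B'}$. Given the field outside $B$, the variable $X_B$ is an odd function of $(h_x)_{x\in B}$, with partial derivatives bounded by $2$. It is thus centred and $2\sqrt{|B|}$-Lipschitz, and Gaussian concentration gives \eqref{subgauss}.

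We call $(b,\cS)$ \emph{admissible} if, for every $\sigma\in\cS$ and every hull $A$ of $\sigma$,
$$ \sigma^A\in\cS\qquad\text{and}\qquad\sum_{x\in A}|b_x|\le|\partial A|/4.$$
For example, $(0,\Omega_\Lambda)$ is admissible if $\Lambda^c$ is connected.

\begin{proposition}\label{prop:peierls}
Let $(b,\cS)$ be admissible and let $\nu=\mu^{h+b}_\Lambda(\cdot\mid\cS)$. Fix $x\in\Z^d$ and $m\ge1$. With probability at least $1-p_m$, we have $\nu(E_A)\le e^{-\beta|\partial A|}$ for all droplets $A\ni x$ with $|\partial A|\ge m$, and hence $\nu(\cL_{x,m})\le e^{-\beta m/2}$.
\end{proposition}

\begin{proof}
For $\sigma\in\cS\cap E_A$ we have
$$ w_\Lambda^{h+b}(\sigma)=e^{-2\beta|\partial A|+2\beta\sum_{y\in A}b_y\sigma_y}\,w_\Lambda^{h^A+b}(\sigma^A)\le e^{-\frac32\beta|\partial A|}\,w_\Lambda^{h^A+b}(\sigma^A).$$
The map $\sigma\mapsto\sigma^A$ is an injection of $\cS\cap E_A$ into $\cS$. Thus $\nu(E_A)\le e^{-\frac32\beta|\partial A|+\beta X_A}$, and Lemma \ref{lem:chain} applies. The last assertion follows from \eqref{count} if $\beta_0$ is large.
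\end{proof}

The next lemma, valid for every field, says that a spin outside all large hulls is screened from what happens far away.

\begin{lemma}\label{lem:screen}
Let $B$ be the box of radius $m\ge1$ centred at $x$. Let $\cS\subset\Omega_\Lambda$ be a non-empty event determined by the minus clusters that are not contained in $B$. Then $\nu=\mu^\phi_\Lambda(\cdot\mid\cS)$ satisfies
$$ \nu(\sigma_x=-1)\le\mu^\phi_B(\sigma_x=-1)+\nu(\cL_{x,m}).$$
\end{lemma}

\begin{proof}
Let $W$ be the union of the minus clusters not contained in $B$. It determines whether $\cS$ holds. Given $W$, the spins are minus on $W$, and plus on the outer neighbours of $W$ and on $(B\cap\Lambda)^c\setminus W$. On the remaining set $U\subset B$ they have law $\mu^\phi_U$, which dominates $\mu^\phi_B$. Hence $\nu(\sigma_x=-1,\,x\notin W)\le\mu^\phi_B(\sigma_x=-1)$. If $x\in W$, then $\cL_{x,m}$ holds by \eqref{iso}.
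\end{proof}

\section{Bounds for arbitrary fields}\label{sec:flow}

\subsection{The flow method in a droplet}

\begin{lemma}\label{lem:flow}
For every droplet $A$, every field $\phi$ and every $g:\Omega_A\to\R$,
$$ \Var_{\mu^\phi_A}(g)\le2|A|\,e^{2\beta|\partial A|}\,\cE_A(g).$$
\end{lemma}

\begin{proof}
Write $\mu=\mu^\phi_A$ and list $A$ in lexicographic order as $x_1,\dots,x_{|A|}$. Fix $i$. A line parallel to an axis contains at most one edge joining $\{x_j:j\le i\}$ to $\{x_j:j>i\}$. If the line meets $A$, it contains at least two edges of $\partial A$. So at most $|\partial A|/2$ edges join these two sets.

Given $\sigma,\sigma'\in\Omega_A$, let $\eta^i$ agree with $\sigma'$ on $x_1,\dots,x_i$ and with $\sigma$ elsewhere. Let $\bar\eta^i$ be defined with $\sigma$ and $\sigma'$ exchanged. In passing from $(\sigma,\sigma')$ to $(\eta^i,\bar\eta^i)$ the field terms are conserved. Each of the edges counted above changes the total interaction by at most $4$. Hence
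$$ \mu(\sigma)\mu(\sigma')\le e^{2\beta|\partial A|}\mu(\eta^i)\mu(\bar\eta^i).$$
Consider the pairs $(\sigma,\sigma')$ whose path $(\eta^j)_j$ uses a given oriented transition $\eta\to\eta^{x_i}$. Such a pair is determined by $\bar\eta^{i-1}$, and also by $\bar\eta^i$. Their total $\mu\otimes\mu$ weight is therefore at most
$$ e^{2\beta|\partial A|}\min\big(\mu(\eta),\mu(\eta^{x_i})\big)\le2e^{2\beta|\partial A|}\frac{\mu(\eta)\mu(\eta^{x_i})}{\mu(\eta)+\mu(\eta^{x_i})}.$$
We conclude by writing $\Var_\mu(g)=\frac12\sum\mu(\sigma)\mu(\sigma')(g(\sigma)-g(\sigma'))^2$ and using the Cauchy--Schwarz inequality along the paths, which have at most $|A|$ steps.
\end{proof}

\subsection{Proof of Proposition \ref{prop:release}}
Let $g_+:=\mu(g\mid\sigma_x=1)$. When $\sigma_x=-1$, let $A_x$ be the hull of the minus cluster of $x$. The function $g_+-g$ has mean zero on $\{\sigma_x=1\}$ and is at most one. Thus
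\begin{equation}\label{split}
g_+-\mu(g)=\mu\big(\ind_{\{\sigma_x=-1\}}(g_+-g)\big)\le\mu(\cL_{x,m})+\sum_{A}\mu\big(\ind_{\{A_x=A\}}(g_+-g)\big),
\end{equation}
where the sum is over droplets with $x\in A\subset\Lambda$ and $|\partial A|<m$.

Fix such an $A$, and let $F$ be the increasing event that all outer neighbours of $A$ are plus. Then $\{A_x=A\}=F\cap G$ for an event $G$ that depends only on the spins in $A$. Given $F$, the spins in $A$ have law $\mu_A:=\mu^\phi_A$ and are independent of those outside $A$. Let $\bar g$ be the function of the spins in $A$ obtained by averaging $g$ over the outside spins under $\mu(\cdot\mid F)$. The FKG inequality for $\mu(\cdot\mid\sigma_x=1)$ gives
$$ g_+\le\mu(g\mid F,\ \sigma_x=1)=\mu_A(\bar g\mid\sigma_x=1).$$
Let $q:=\mu_A(\sigma_x=1)$, and note that $q\ge\frac12e^{-2\beta(2d+|\phi_x|)}$. By the Cauchy--Schwarz inequality, the term of $A$ in \eqref{split} is at most
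$$ \mu(F)\Big(\big|\mu_A(\bar g\mid\sigma_x=1)-\mu_A(\bar g)\big|+\mu_A\big(|\bar g-\mu_A(\bar g)|\big)\Big)\le2q^{-1/2}\sqrt{\mu(F)\Var_{\mu_A}(\bar g)}.$$
By Jensen's inequality, $\mu(F)\cE_A(\bar g)\le\cE_\Lambda(g)$. Using Lemma \ref{lem:flow} and \eqref{iso}, we bound the term by $e^{C\beta m+\beta|\phi_x|}\sqrt{\cE_\Lambda(g)}$. By \eqref{count} there are at most $e^{Cm}$ terms. \qed

\section{Lower bounds}\label{sec:lower}

\subsection{Construction of a trap}
Let $Q$ be a cube of side $\ell$ contained in a box $\Lambda$. Set
$$ a_*:=4d+2,\qquad V:=\Big(\frac{\ell}{4a_*}\Big)^d,\qquad b^a:=-\frac a\ell\,\ind_Q\quad\text{for }a\in[0,a_*].$$
We use the two events
\begin{align*}
\cS&:=\{\sigma\in\Omega_\Lambda:\ |A\cap Q|<V\text{ for every hull $A$ of }\sigma\},\\
\cM&:=\{\sigma\in\Omega_\Lambda:\ \text{at least $\ell^d/4$ spins of $Q$ are minus}\}.
\end{align*}
The event $\cM$ is decreasing. The event $\cS$ is increasing, because raising spins can only shrink hulls. We write $\mu_a:=\mu_\Lambda^{h+b^a}$ and $\nu_a:=\mu_a(\cdot\mid\cS)$, and we let $\cE_a$ be the Dirichlet form for the field $h+b^a$.

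The pair $(b^a,\cS)$ is admissible. To check this, let $A$ be a hull of $\sigma\in\cS$. By \eqref{iso},
\begin{equation}\label{adm}
\sum_{x\in A}|b^a_x|\le\frac{a_*}{\ell}\,V^{1/d}|A|^{(d-1)/d}\le\frac{|\partial A|}4.
\end{equation}
Moreover the outer neighbours of $A$ are plus. So each minus cluster of $\sigma^A$ is either a minus cluster of $\sigma$ or a subset of $A$, and in the second case its hull lies in $A$. Thus $\sigma^A\in\cS$.

The following proposition says that $\cS$ is hard to leave for every $a$, and that it goes from typical to atypical as $a$ increases from $0$ to $a_*$. Its proof is postponed to Section \ref{sec:trapproof}.

\begin{proposition}\label{prop:trap}
There is $c_2=c_2(d)>0$ such that the following holds as $\ell\to\infty$, uniformly in $Q$ and $\Lambda$.
\begin{itemize}
\item[(i)] For large $\ell$ and each $a\in[0,a_*]$, with probability at least $1-\ell^{-2d}$,
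$$\cE_a(\ind_\cS)\le e^{-c_2\beta\ell^{d-1}}\mu_a(\cS).$$
\item[(ii)] With probability tending to one, $\nu_{a_*}(\cM)\le1/8$ and $\mu_{a_*}(\cM^c)\le e^{-\beta\ell^{d-1}}$.
\item[(iii)] $\EE[\mu_0(\cS)]\to1$ and $\EE[\mu_{a_*}(\cS)]\to0$.
\end{itemize}
\end{proposition}

The law of $h+b^a$ has a density $L_a$ with respect to $\PP$, which depends only on the field in $Q$. A Gaussian computation gives the cost of the trap:
\begin{equation}\label{cost}
\EE[L_a^2]=\exp(a^2\eps^{-2}\ell^{d-2}).
\end{equation}

\subsection{The lower bound in Theorem \ref{th:auto}}
Given a large $t$, let $\ell$ be the least integer with $t\le e^{c_2\beta\ell^{d-1}/2}$. Fix a cube $Q$ of side $\ell$ and a box $\Lambda\supset Q$, and let $M:=\sum_{x\in Q}\sigma_x$. We have
$$ \frac{d}{da}\mu_a(\cS)=-\frac\beta\ell\,\Cov_{\mu_a}(\ind_\cS,M).$$
By Proposition \ref{prop:trap}(iii) there is therefore a deterministic $a\in[0,a_*]$ such that
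\begin{equation}\label{balanced}
\EE\big[\Cov_{\mu_a}(\ind_\cS,M)\big]\ge\frac{\ell}{2\beta a_*}\ge2.
\end{equation}

Let $P:=P^\Lambda_{t/2}$ for the field $h+b^a$. By reversibility,
$$ \Cov_{\mu_a}(\ind_\cS,M)=\Cov_{\mu_a}(\ind_\cS,PM)+\mu_a\big((\ind_\cS-P\ind_\cS)M\big).$$
The first term is at most $\sum_{x\in Q}\rho^{h+b^a}_{x,\Lambda}(t)^{1/2}$. For the second, note that $\mu_a(|\ind_\cS-P\ind_\cS|)$ is the probability that the stationary chain is on different sides of $\cS$ at times $0$ and $t/2$. The second term is thus at most $\ell^d\min(1,t\,\cE_a(\ind_\cS))$. By Proposition \ref{prop:trap}(i), its expectation is at most
$$\ell^d\big(te^{-c_2\beta\ell^{d-1}}+\ell^{-2d}\big)\le1.$$
Combining this with \eqref{balanced}, the Cauchy--Schwarz inequality and \eqref{cost}, we get
$$ 1\le\sum_{x\in Q}\EE\Big[L_a\,\rho^h_{x,\Lambda}(t)^{1/2}\Big]\le e^{a_*^2\eps^{-2}\ell^{d-2}/2}\sum_{x\in Q}\EE\big[\rho^h_{x,\Lambda}(t)\big]^{1/2}.$$
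The right side does not involve $a$. Let $\Lambda\uparrow\Z^d$. By \eqref{conv} and translation invariance,
$$ \bar\rho(t)\ge\ell^{-2d}\exp(-a_*^2\eps^{-2}\ell^{d-2}).$$
Since $\ell\le C(\beta^{-1}\log t)^{1/(d-1)}$, this is the first inequality in \eqref{main}. \qed

\subsection{The lower bound in Theorem \ref{th:mix}}
Let $\Lambda=\{1,\dots,N\}^d$, and set
$$ \ell:=\big\lfloor(a_*^{-2}\eps^2\log N)^{1/(d-2)}\big\rfloor,\qquad t:=\tfrac18e^{c_2\beta\ell^{d-1}}.$$
For large $N$ we have $\log t\ge c\beta(\eps^2\log N)^{1/\gamma}$.

Suppose first that a trap is planted: the field is $h+b^{a_*}$ for a given cube $Q\subset\Lambda$. Start the dynamics from $\nu_{a_*}$. Until it leaves $\cS$, it coincides with the chain in which exits from $\cS$ are rejected, and that chain is stationary. Hence it leaves $\cS$ before time $t$ with probability at most $t\,\cE_{a_*}(\ind_\cS)/\mu_{a_*}(\cS)$. Since $\cM$ is decreasing, parts (i) and (ii) of Proposition \ref{prop:trap} show that, with probability tending to one,
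$$ P^\Lambda_t(\oplus,\cM)\le\nu_{a_*}P^\Lambda_t(\cM)\le\tfrac18+\tfrac18\qquad\text{and}\qquad\mu_{a_*}(\cM)\ge\tfrac34.$$
The distance to equilibrium is non-increasing in time. So $\tmix(N)\ge t$ with probability tending to one for the planted field, uniformly in $Q$.

We now remove the planting by a second moment argument. The box $\Lambda$ contains $J:=\lfloor N/\ell\rfloor^d$ disjoint cubes of side $\ell$. Let $L^{(1)},\dots,L^{(J)}$ be the corresponding densities $L_{a_*}$. They are independent and have mean one. By \eqref{cost} their second moments are at most $N$. Therefore $\EE\big|1-J^{-1}\sum_jL^{(j)}\big|\le\sqrt{N/J}$, and
$$ \PP\big(\tmix(N)<t\big)\le\frac1J\sum_{j=1}^J\EE\big[L^{(j)}\ind_{\{\tmix(N)<t\}}\big]+\sqrt{N/J}\longrightarrow0.$$
\qed

\subsection{Proof of Proposition \ref{prop:trap}}\label{sec:trapproof}
Let $m:=\lceil V^{(d-1)/d}/(4d)\rceil$, so that $m\ge c\ell^{d-1}$.

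\smallskip
\noindent\emph{Proof of (i).} From the definition of the Dirichlet form,
$$ \cE_a(\ind_\cS)\le\mu_a(\cS)\,\nu_a\big(\#\{z\in\Lambda:\sigma^z\notin\cS\}\big).$$
Let $\sigma\in\cS$ and $\sigma^z\notin\cS$. Then $\sigma_z=1$, and the hull $A'$ of the cluster of $z$ in $\sigma^z$ satisfies $|A'\cap Q|\ge V$. This cluster consists of $z$ and at most $2d$ minus clusters of $\sigma$ adjacent to $z$. Each edge of $\partial A'$ either contains $z$ or belongs to the boundary of the hull of one of these clusters. Let $A$ be the one of these hulls with the largest boundary. Then
$$|\partial A'|\le2d+2d|\partial A|\le4d|\partial A|.$$
By \eqref{iso}, $|\partial A|\ge m$, and $A\subset A'$ lies within distance $4d|\partial A|$ of $Q$. Also $z$ belongs to $A$ or is adjacent to it, which leaves at most $2|\partial A|^2$ choices of $z$ for a given $A$. Thus
$$ \nu_a\big(\#\{z:\sigma^z\notin\cS\}\big)\le\sum_{n\ge m}2n^2\sum_{A}\nu_a(E_A),$$
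where $A$ runs over the droplets with $|\partial A|=n$ that lie within distance $4dn$ of $Q$.

For large $\ell$ we have $n\ge\ell$, so each such droplet contains one of $Cn^d$ given sites. Apply Proposition \ref{prop:peierls} at each of these sites, with $n$ in place of $m$, and use \eqref{count}. Outside an event of probability $\sum_{n\ge m}Cn^dp_n\le\ell^{-2d}$, the double sum is at most
$$\sum_{n\ge m}Cn^{d+2}e^{(C-\beta)n}\le e^{-\beta m/2}.$$

\smallskip
\noindent\emph{Proof of (ii).} Write $b=b^{a_*}$. On $\cM^c$ we have $\sum_{x\in Q}\sigma_x>\ell^d/2$. Since $|\partial Q|=2d\ell^{d-1}$, flipping spins and fields in $Q$ gives, for $\sigma\in\cM^c$,
$$ w^{h+b}_\Lambda(\sigma)\le e^{(4d-a_*)\beta\ell^{d-1}}\,w_\Lambda^{h^Q+b}(\sigma^Q).$$
Hence $\mu_{a_*}(\cM^c)\le e^{-2\beta\ell^{d-1}+\beta X_Q}$, where $X_Q$ is defined by \eqref{defX} for the pair $(b,\Omega_\Lambda)$. By \eqref{subgauss}, $\PP(X_Q>\ell^{d-1})\le\exp(-\ell^{d-2}/(8\eps^2))$. This proves the second claim.

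For the first claim, let $r:=\lfloor\sqrt\ell\rfloor$, and let $B_x$ be the box of radius $r$ centred at $x\in Q$. For large $\ell$ we have $|B_x|<V$, so clusters contained in $B_x$ play no role in $\cS$. Lemma \ref{lem:screen} gives
$$ \nu_{a_*}(\sigma_x=-1)\le Y_x+\nu_{a_*}(\cL_{x,r}),\qquad Y_x:=\mu^{h+b}_{B_x}(\sigma_x=-1).$$
The bound \eqref{adm} applies to every droplet in $B_x$, so $(b,\Omega_{B_x})$ is admissible. By Proposition \ref{prop:peierls},
$$ \EE[Y_x]\le p_1+e^{-\beta/2}\le\tfrac1{100},\qquad\EE[\nu_{a_*}(\cL_{x,r})]\le p_r+e^{-\beta r/2}\longrightarrow0.$$
The variables $Y_x$ take values in $[0,1]$ and are independent at distance greater than $2r$. Apply Chebyshev's inequality to $\sum_{x\in Q}Y_x$ and Markov's inequality to $\sum_{x\in Q}\nu_{a_*}(\cL_{x,r})$. With probability tending to one,
$$\sum_{x\in Q}\nu_{a_*}(\sigma_x=-1)\le\ell^d/32,$$
and then $\nu_{a_*}(\cM)\le1/8$.

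\smallskip
\noindent\emph{Proof of (iii).} By \eqref{iso}, $\cS^c\subset\bigcup_{x\in Q}\cL_{x,m}$. Proposition \ref{prop:peierls} for the pair $(0,\Omega_\Lambda)$ gives $\EE[\mu_0(\cS^c)]\le\ell^d(p_m+e^{-\beta m/2})$, which tends to zero. The second limit follows from (ii), because $\mu_{a_*}(\cS)\,\nu_{a_*}(\cM^c)\le\mu_{a_*}(\cM^c)$. \qed

\section{Upper bounds}\label{sec:upper}

\subsection{Releasing the spins one at a time}
In this section the field is $h$, and we set $C_2:=2C_1+3$.

\begin{proposition}\label{prop:censor}
Let $\Lambda$ be a box and $m\ge1$. With probability at least $1-3|\Lambda|p_m$, for all $x\in\Lambda$ and all $t\ge|\Lambda|e^{C_2\beta m}$,
$$ P^\Lambda_t\sigma_x(\oplus)-\mu^h_\Lambda(\sigma_x)\le4|\Lambda|e^{-\beta m/2}.$$
\end{proposition}

\begin{proof}
List $\Lambda$ in lexicographic order as $x_1,\dots,x_n$, and set $\Lambda_i:=\{x_1,\dots,x_i\}$ and $\mu_i:=\mu^h_{\Lambda_i}$. In particular $\mu_0$ is the point mass at $\oplus$. Each $\Lambda_i$ has connected complement, since from any site of $\Lambda\setminus\Lambda_i$ one can leave $\Lambda$ by increasing the first coordinate. By Proposition \ref{prop:peierls} and the Gaussian tail bound, with probability at least $1-3np_m$,
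\begin{equation}\label{good}
\mu_i(\cL_{x_i,m})\le e^{-\beta m/2}\quad\text{and}\quad|h_{x_i}|\le m\qquad\text{for all }i\le n.
\end{equation}
We assume \eqref{good} from now on.

Let $T:=e^{C_2\beta m}$. Consider the dynamics started from $\oplus$ in which the updates at $x_i$ are censored until time $(i-1)T$. Its law $\pi_i$ at time $iT$ satisfies $\pi_0=\mu_0$ and $\pi_i=\pi_{i-1}P_T^{\Lambda_i}$. We claim that for every increasing $g:\Omega_{\Lambda_i}\to[0,1]$,
\begin{equation}\label{induction}
\pi_i(g)\le\mu_i(g)+2ie^{-\beta m/2}.
\end{equation}
This is clear for $i=0$. Assume it for $i-1$, and let $g':=P_T^{\Lambda_i}g$. This function is increasing, takes values in $[0,1]$, and has the same mean as $g$ under $\mu_i$. Since $\mu_{i-1}=\mu_i(\cdot\mid\sigma_{x_i}=1)$,
$$ \pi_i(g)=\pi_{i-1}(g')\le\mu_i(g'\mid\sigma_{x_i}=1)+2(i-1)e^{-\beta m/2}.$$
By Proposition \ref{prop:release}, \eqref{energy} and \eqref{good},
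$$ \mu_i(g'\mid\sigma_{x_i}=1)-\mu_i(g')\le e^{-\beta m/2}+e^{(C_1+1)\beta m}T^{-1/2}=2e^{-\beta m/2}.$$
This proves \eqref{induction}.

The censored spins are all plus. The graphical construction therefore shows that $\pi_n$ dominates $P^\Lambda_{nT}(\oplus,\cdot)$; we do not need the general censoring inequality of \cite{PW} used in \cite{LY}. To finish, apply \eqref{induction} with $i=n$ and $g=\frac12(1+P^\Lambda_{t-nT}\sigma_x)$.
\end{proof}

\subsection{The upper bound in Theorem \ref{th:mix}}
Let $\Lambda=\{1,\dots,N\}^d$ and
$$m:=\big\lceil\big((d+1)c_0^{-1}\eps^2\log N\big)^{1/\gamma}\big\rceil,$$
so that $3N^dp_m\le3/N$. Couple the dynamics started from $\oplus$ monotonically with a stationary one. On the event of Proposition \ref{prop:censor}, at time $t=N^de^{C_2\beta m}$,
$$ \|P^\Lambda_t(\oplus,\cdot)-\mu^h_\Lambda\|_{\mathrm{TV}}\le\frac12\sum_{x\in\Lambda}\big(P^\Lambda_t\sigma_x(\oplus)-\mu^h_\Lambda(\sigma_x)\big)\le2N^{2d}e^{-\beta m/2}.$$
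Since $\gamma<1$, we have $m/\log N\to\infty$. Hence the right side tends to zero, and $\log t\le C\beta(\eps^2\log N)^{1/\gamma}$ for large $N$. \qed

\subsection{The upper bounds in Theorem \ref{th:auto}}
Let $B$ be the box of radius $m$ centred at the origin. By monotonicity,
\begin{equation}\label{twoterms}
\delta^h(t)\le\big(P^B_t\sigma_0(\oplus)-\mu^h_B(\sigma_0)\big)+\big(\mu^h_B(\sigma_0)-\mu^h(\sigma_0)\big).
\end{equation}
The first term is controlled by Proposition \ref{prop:censor}. For the second, let $\Lambda\supset B$ be a box. Lemma \ref{lem:screen} with $\cS=\Omega_\Lambda$ and Proposition \ref{prop:peierls} give
$$ \PP\big(\mu^h_B(\sigma_0)-\mu^h_\Lambda(\sigma_0)>2e^{-\beta m/2}\big)\le p_m.$$
These events increase with $\Lambda$, so the same bound holds with $\mu^h$ in place of $\mu^h_\Lambda$. Thus, outside an event of probability at most $Cm^dp_m$,
\begin{equation}\label{final}
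\delta^h(t)\le Cm^de^{-\beta m/2}\qquad\text{for all }t\ge(2m+1)^de^{C_2\beta m}.
\end{equation}

For large $t$, the choice $m=\lfloor\log t/(2C_2\beta)\rfloor$ is allowed in \eqref{final}. Since $\delta^h(t)\le2$, we obtain
$$ 2\bar\delta(t)\le Cm^d\big(p_m+e^{-\beta m/2}\big)\le\exp\big(-c\,\eps^{-2}(\beta^{-1}\log t)^\gamma\big),$$
which is the last inequality in \eqref{main}. Finally, $\sum_mm^dp_m<\infty$. By the Borel--Cantelli lemma, almost surely \eqref{final} holds for all large $m$. The same choice of $m$ then gives $2\delta^h(t)\le t^{-1/(5C_2)}$ for all large $t$. Together with \eqref{middle}, this completes the proof. \qed

\end{document}
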